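\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Coulomb decay and embedded eigenvalues]{On Schr\"odinger operators with Coulomb decay and arbitrary bounded sets of embedded eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Schr\"odinger operators, embedded eigenvalues, dense point spectrum, Coulomb decay, Talbot effect.}
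\thanks{{\em 2020 Mathematics Subject Classification.} Primary: 35J10. Secondary: 35P05, 81Q10.}

\begin{document}

\begin{abstract}
We study Schr\"odinger operators on $L^2(\R^d)$, $d\geq2$, of the form
\[
Hu=-\Delta u+Vu,\qquad |V(x)|\leq\frac{a}{1+|x|},
\]
with $V$ real. On the half-line, this decay forces the positive eigenvalues to be summable. We prove that the restriction disappears in every dimension $d\geq2$: any countable subset of $(0,4a^2/\pi^2)$ consists of eigenvalues of one such operator. No condition on the spacing of the eigenvalues is needed, and the constant is the one that the half-line requires for a single eigenvalue. In particular, the embedded eigenvalues can be dense in an interval. Together with Kato's theorem, this shows that a countable set of positive numbers can be embedded by a potential $O(1/|x|)$ if and only if it is bounded.
\end{abstract}
\maketitle

\section{introduction}

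Let $H$ be the self-adjoint operator on $L^2(\R^d)$ given by
\begin{equation}\label{H}
Hu=-\Delta u+Vu,
\end{equation}
where $V$ is real, bounded and tends to zero at infinity. Its essential spectrum is $[0,\infty)$, so every positive eigenvalue is embedded. The critical decay for such eigenvalues is the Coulomb rate
\begin{equation}\label{coulomb}
|V(x)|\leq\frac{a}{1+|x|}.
\end{equation}
Kato \cite{Kato} proved that there is no eigenvalue above $a^2$ if $\limsup|x||V(x)|\leq a$. Thus potentials $o(1/|x|)$ have no positive eigenvalues, whereas the example of von Neumann and Wigner \cite{vNW} has one and satisfies \eqref{coulomb}. On the half-line, Atkinson and Everitt \cite{AE} showed that the optimal bound for one eigenvalue is $4a^2/\pi^2$. For the discrete half-line, see \cite{CLL}.

The next question is which \emph{sets} can be embedded, and it has been studied mostly in one dimension. Naboko \cite{Na} and Simon \cite{Si} embedded dense sets using potentials bounded by $h(x)/(1+x)$, where $h$ tends to infinity as slowly as one likes. Kiselev \cite{Ki} obtained singular continuous spectrum under the same bound. Jitomirskaya and Liu \cite{JL} introduced a piecewise construction, which Liu and Ong \cite{LO} adapted to periodic backgrounds under a non-resonance condition. Liu and Lyu \cite{LL} treated resonant eigenvalues of discrete operators. Lyu and Yang \cite{LY}, whose paper is our starting point, allowed certain resonances for periodic backgrounds. They embed finite sets with decay $O(1/x)$ and countable sets with decay $h(x)/(1+x)$.

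The factor $h$ cannot be removed from these results. Kiselev, Last and Simon \cite{KLS} proved that on the half-line \eqref{coulomb} implies
\begin{equation}\label{KLS}
\sum_jE_j\leq\frac{a^2}{2}
\end{equation}
for the positive eigenvalues $E_j$. The reason is that the eigenvalue $k^2$ needs a component of $xV(x)$ of size proportional to $k$ at the frequency $2k$, and these components obey Bessel's inequality.

Much less is known in higher dimensions. Radial examples come from the half-line. The non-radial examples of Ionescu and Jerison \cite{IJ} and Frank and Simon \cite{FS}, and the recent ones of Ganguly and Liu \cite{GL} on $\Z^2$, are designed for one eigenvalue. In the continuum examples one chooses the eigenfunction $u$ and sets $V=E+\Delta u/u$, which leaves no freedom for a second energy. We know of no published example of a potential $O(1/|x|)$ whose eigenvalues are dense in an interval.

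We show that for $d\geq2$ there is no analogue of \eqref{KLS}. Under the bound \eqref{coulomb}, all points of an arbitrary countable subset of $(0,4a^2/\pi^2)$ can be made eigenvalues at once. The precise statements are Theorems \ref{main} and \ref{iff}.

There are three difficulties. First, far from the origin the equation nearly decouples into half-line problems along rays, and \eqref{KLS} applies to each ray. Different eigenfunctions must therefore live on different rays, although none of them can vanish on an open set. We use diffraction to sort the solutions, again and again, into interlaced sets of directions of width about $|x|^{-1/2}$. After each sorting the whole allowance $a/|x|$ is available to every solution on its own set. Second, the Cauchy problem in $|x|$ is ill posed, so the potential cannot be defined by solving differential equations for Pr\"ufer angles. We build approximate solutions and remove their errors by small changes of the potential farther out. Third, each new solution has to cross the non-radial potential already built and come out with an amplitude that vanishes nowhere. We start it with a random phase of high angular frequency.

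Several ingredients are borrowed. Working annulus by annulus follows \cite{JL,LO}, and damping by a square wave comes from \cite{AE}. The sorting rests on the fractional Talbot effect \cite{BK}. The corrections use the moment method of control theory \cite{FR} and a Carleman inequality from \cite{Ho}. Randomization is a known way to improve Sobolev embeddings; see \cite{BL}.

Section 2 contains notation, a solvability estimate and the main results. Section 3 introduces a substitute for the Pr\"ufer variables. In Section 4 we construct a potential on an annulus that damps $n$ solutions simultaneously. Section 5 solves the moment problems needed for the corrections. In Section 6 we assemble the potential and prove the theorems. A probabilistic lemma is proved in the appendix.

\section{estimates of solutions and main results}

Throughout, $d\geq2$ and $a>0$ are fixed, and $k_*=2a/\pi$. Write $x=r\omega$ with $\omega\in\Sp=\Sp^{d-1}$, and $B_R=\{r<R\}$. A prime denotes $\partial_r$. Let $L=-\Delta_\Sp$, which equals $\ell(\ell+d-2)$ on spherical harmonics of degree $\ell$. Put
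\[
V_*=-\frac{(d-1)(d-3)}{4r^2},\qquad P_k=-\partial_r^2+r^{-2}L-k^2 .
\]
If $u=r^{-(d-1)/2}v$ and $V=V_*+U$, then
\begin{equation}\label{polar}
(-\Delta+V-k^2)u=r^{-(d-1)/2}(P_k+U)v,
\end{equation}
and the norm of $u$ in $L^2(dx)$ is the norm of $v$ in $L^2(dr\,d\omega)$.

For a large parameter $R$ and integers $p\geq0$, we measure functions on $\Sp$ at the scale $R^{-1/2}$:
\[
|f|_p=\sum_{i\leq p}R^{-i/2}\|\nabla^if\|_{L^\infty(\Sp)},\qquad
\|f\|_p=\|(1+L/R)^{p/2}f\|_{L^2(\Sp)} .
\]
The product, Sobolev and interpolation inequalities give, uniformly in $R$ and for $q>p$,
\begin{equation}\label{sob}
\begin{gathered}
\|fg\|_p\leq C|f|_p\|g\|_p,\qquad |f|_p\leq CR^{(d-1)/4}\|f\|_{p+d},\\
|f|_p\leq C|f|_0^{1-p/q}|f|_q^{p/q}.
\end{gathered}
\end{equation}
If $f$ is a sum of harmonics of degree at most $\ell$, where $\ell\geq1$, then
\begin{equation}\label{nik}
\|f\|_{L^\infty(\Sp)}\leq C\ell^{(d-1)/2}\|f\|_{L^2(\Sp)} .
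\end{equation}

We write $f=\cO(R^{-\sigma})$ if for every $p$ there are $C_p$ and $R_p$ such that $|f|_p\leq C_pR^{-\sigma}$ for $R\geq R_p$, uniformly in $r$ on the interval considered. The symbols $\cO(R^{-\infty})$ and $O(R^{-\infty})$ mean that the bound holds for every $\sigma$. All statements involving $R$ are made for large $R$. Constants may depend on $d$, $a$, the finitely many energies in use and the constants in the hypotheses. They never depend on $R$ or on the phases $\phi_j$ introduced below.

\begin{lemma}[{\cite[Proposition 14.7.1]{Ho}}]\label{carleman}
If $k,\tau>0$ and $g\in C_0^\infty(\R^d\setminus\{0\})$, then
\[
2k^2\tau\int|g|^2r^\tau\,dx\leq\int|(\Delta+k^2)g|^2r^{\tau+2}\,dx .
\]
\end{lemma}

\begin{lemma}\label{solve}
For each $k>0$ there is $\beta_0$ with the following property. Let $V$ be real and satisfy \eqref{coulomb}, and let $f\in L^2(\R^d)$ be real and vanish on $B_1$. Then $(-\Delta+V-k^2)w=f$ has a real solution $w\in H^2_{loc}(\R^d)$ with $\|w\|_{H^1(B_{2R})}\leq R^{\beta_0}\|f\|_{L^2}$ for all $R\geq2$.
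\end{lemma}

\begin{proof}
Choose $\tau>2$ with $k\sqrt{2\tau}\geq a+1$. A cutoff near the origin extends Lemma \ref{carleman} to all $g\in C_0^\infty(\R^d)$. By \eqref{coulomb} and the support of $f$,
\[
\Big|\int fg\,dx\Big|\leq\|f\|_{L^2}\|r^{\tau/2}g\|_{L^2}\leq\|f\|_{L^2}\|r^{\tau/2+1}(-\Delta+V-k^2)g\|_{L^2}.
\]
The Hahn--Banach theorem gives a real distributional solution with $\|r^{-\tau/2-1}w\|_{L^2}\leq\|f\|_{L^2}$. Interior elliptic estimates complete the proof.
\end{proof}

We can now state the results.

\begin{theorem}\label{main}
Let $d\geq2$ and $a>0$, and let $S$ be any finite or countable subset of $(0,4a^2/\pi^2)$. There is a real measurable potential $V$ with
\[
|V(x)|\leq\frac{a}{1+|x|}\qquad\text{for all }x\in\R^d
\]
such that every point of $S$ is an eigenvalue of $-\Delta+V$ on $L^2(\R^d)$. Moreover, $V$ can be taken to vanish on any given ball.
\end{theorem}

\begin{theorem}\label{iff}
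Let $d\geq2$ and let $S\subset(0,\infty)$ be countable. There is a real bounded potential $V=O(1/|x|)$ for which every point of $S$ is an eigenvalue of $-\Delta+V$ if and only if $S$ is bounded.
\end{theorem}

\begin{remark}
Taking $S$ dense gives eigenvalues dense in $[0,4a^2/\pi^2]$, for every $a>0$. By \cite{Kato}, the decay cannot be improved to $o(1/|x|)$. By \cite{AE} and separation of variables, a radial potential satisfying \eqref{coulomb} has no eigenvalue at all above $4a^2/\pi^2$. Theorem \ref{main} does not assert that $H$ has no other eigenvalues, or that $V$ is continuous. We do not treat periodic backgrounds.
\end{remark}

After enlarging $S$, we may assume that $S=\{k_j^2\}_{j\geq1}$ with distinct $k_j\in(0,k_*)$. We write $P_j=P_{k_j}$ and $\psi_j=k_jr+\phi_j$, where the $\phi_j$ are real constants. Note that $P_j\cos\psi_j=0$.

\section{modified amplitude transformation}

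Fix $k>0$, and let $\Pi_\Lambda$ be the spectral projection of $L$ onto $[0,\Lambda^2]$. For $r\geq2\Lambda/k$ and real $U$ and $f$, consider the truncated equation
\begin{equation}\label{trunc}
-v''+r^{-2}L\Pi_\Lambda v-k^2v+Uv=f .
\end{equation}
If the norms $|U|_p$ are bounded, this is an ordinary differential equation with bounded coefficients in each norm $\|\cdot\|_p$. For $r^2\geq R$ and every $N$, the truncation error satisfies
\begin{equation}\label{truncerr}
\|r^{-2}L(1-\Pi_\Lambda)v\|_p\leq(\sqrt R/\Lambda)^N\|v\|_{p+N+2}.
\end{equation}

Put $\kappa(r)=(k^2-r^{-2}L\Pi_\Lambda)^{1/2}$ and $\eta(r)=\Lambda^2/r^2$. In every operator norm induced by $\|\cdot\|_p$,
\begin{equation}\label{kappa}
\|\kappa-k\|+\|\kappa^{\pm1/2}-k^{\pm1/2}\|+r\|\kappa'\|\leq C\eta(r).
\end{equation}
For real $v$, define two complex amplitudes:
\[
[v]=e^{-ikr}(v-ik^{-1}v'),\qquad z=k^{-1/2}e^{-ikr}(\kappa^{1/2}v-i\kappa^{-1/2}v').
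\]
Then $v=\re(e^{ikr}[v])$ and $v'=\re(ike^{ikr}[v])$. Also $\|z\|_p$ is comparable to $\|v\|_p+\|v'\|_p$, and $\|[v]-z\|_p\leq C\eta\|z\|_p$. Differentiation turns \eqref{trunc} into
\begin{equation}\label{zeq}
\begin{split}
z'={}&i(\kappa-k)z+\frac{\kappa'}{2\kappa}e^{-2ikr}\bar z
-\frac i2\kappa^{-1/2}U\kappa^{-1/2}\big(z+e^{-2ikr}\bar z\big)\\
&+ik^{-1/2}e^{-ikr}\kappa^{-1/2}f .
\end{split}
\end{equation}

\begin{lemma}\label{duhamel}
Fix $Q>1$ and $0<\sigma\leq\frac12$, and let $I=[R,QR]$. Suppose that $U$ and $f$ are real, $U=\cO(R^{-1})$, and $\int_I|f|_p\,dr\leq C_pR^{-\sigma}$ for every $p$. Then there is a real $w$ with $w(R)=w'(R)=0$ such that
\[
w,\ w'=\cO(R^{-\sigma/2}),\qquad(P_k+U)w=f+\cO(R^{-\infty}).
\]
\end{lemma}

\begin{proof}
Take $\Lambda=R^{3/4}$, and let $w$ solve \eqref{trunc} with zero Cauchy data. The first term on the right of \eqref{zeq} is skew-adjoint, and the next two have norm at most $C_p/R$. Gronwall's inequality gives
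\begin{equation}\label{energy}
\sup_I\big(\|w\|_p+\|w'\|_p\big)\leq C_p\int_I\|f\|_p\,dr .
\end{equation}
By \eqref{truncerr} and \eqref{sob}, $(P_k+U)w=f+\cO(R^{-\infty})$.

To obtain pointwise bounds we localize. Let $\alpha=\sigma/d$, fix an integer $N\geq d/\alpha$, and take $\omega_0\in\Sp$. Choose cutoffs $\chi_0,\dots,\chi_N$ supported within distance $R^{\alpha-1/2}$ of $\omega_0$, with $\chi_0=1$ near $\omega_0$, $\chi_{i+1}=1$ near $\supp\chi_i$, and $|\nabla^l\chi_i|\leq C_lR^{l(1/2-\alpha)}$. By \eqref{truncerr}, applied to $w$ and to $\chi_iw$, the function $\chi_iw$ solves \eqref{trunc} with right side
\[
\chi_if+r^{-2}[L,\chi_i]\chi_{i+1}w+\cO(R^{-\infty}).
\]
We have $\|\chi_if\|_p\leq CR^{(d-1)(\alpha-1/2)/2}|f|_p$ and $\|r^{-2}[L,\chi_i]g\|_p\leq CR^{-1-\alpha}\|g\|_{p+1}$. Hence \eqref{energy} yields
\[
\sup_I\big(\|\chi_iw\|_p+\|\chi_iw'\|_p\big)\leq CR^{-\sigma+(d-1)(\alpha-1/2)/2}+CR^{-\alpha}\sup_I\|\chi_{i+1}w\|_{p+1}.
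\]
Use this for $i=0,\dots,N-1$, and bound the last term by \eqref{energy}. The Sobolev inequality in \eqref{sob} then gives
\[
|\chi_0w|_p+|\chi_0w'|_p\leq CR^{-\sigma+(d-1)\alpha/2}\leq CR^{-\sigma/2},
\]
uniformly in $\omega_0$.
\end{proof}

On long intervals we remove the free evolution by setting
\[
\Phi(r)=-\int_r^\infty(\kappa(t)-k)\,dt,\qquad\zeta=e^{-i\Phi}z .
\]

\begin{lemma}[Non-resonance]\label{passive}
Let $\cN$ be a finite subset of $\R\setminus\{0,2k\}$. Suppose that on $[r_0,r_1]$ the real potential $U$ has the form
\[
U=\frac1r\sum_{\nu\in\cN}U_\nu e^{i\nu r}+U_*,\qquad|U_*|_p\leq C_pr^{-9/8}.
\]
Assume that $|U_\nu|_p$, and the variation of $r\mapsto U_\nu$ in the norm $|\cdot|_p$ on each interval $[r,2r]$, are at most $C_p$. If $\eta(r_0)+r_0^{-1/8}$ is small, then every real solution of \eqref{trunc} with $f=0$ satisfies
\[
\|\zeta(r)-\zeta(t)\|_p\leq C_p'\big(\eta(r_0)+r_0^{-1/8}\big)\|\zeta(t)\|_p,\qquad r,t\in[r_0,r_1],
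\]
with $C_p'$ independent of $r_0$, $r_1$ and $\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{kappa} and \eqref{zeq}, $\zeta'=(B+\mathcal E)\zeta$, where $B$ and $\mathcal E$ are real-linear, $\|\mathcal E\|\leq C(\eta/r+r^{-9/8})$, and
\[
B\zeta=-\frac{i}{2kr}\sum_{\nu\in\cN}\Big(e^{i\nu r}e^{-i\Phi}U_\nu e^{i\Phi}\zeta+e^{i(\nu-2k)r}e^{-i\Phi}U_\nu e^{-i\Phi}\bar\zeta\Big).
\]
The operators $e^{\pm i\Phi}$ are isometries, their derivatives have norm at most $C\eta$, and none of the frequencies $\nu$, $\nu-2k$ is zero. Integration by parts shows that $G(r)=\int_r^{r_1}B(t)\,dt$ satisfies $\|G(r)\|\leq C(r^{-1}+\eta(r))$. Since $\|B\|\leq C/r$,
\[
\big\|\big((1+G)\zeta\big)'\big\|_p=\|\mathcal E\zeta+G(B+\mathcal E)\zeta\|_p\leq C(\eta/r+r^{-9/8})\|\zeta\|_p .
\]
The claim follows from Gronwall's inequality.
\end{proof}

\section{oscillatory potentials coupled with diffraction}

Fix $Q>1$. Call a function $f$ on $[R,QR]\times\Sp$ \emph{slow} if $[R,QR]$ can be cut into a bounded number of intervals, on each of which $(r\partial_r)^lf=\cO(1)$ for $l=0,1,2$. We consider potentials
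\begin{equation}\label{osc}
U=\frac1r\sum_{\nu\in\cN}U_\nu e^{i\nu r},\qquad U_\nu\text{ slow},\quad U_{-\nu}=\overline{U_\nu},
\end{equation}
where $\cN$ is a fixed finite symmetric subset of $\R\setminus\{0\}$. We set $U_\nu=0$ for $\nu\notin\cN$. At the energy $k^2$, only $U_{2k}$ matters to leading order.

\begin{proposition}\label{average}
Let $0<\sigma\leq\frac12$ and let $U$ satisfy \eqref{osc}. Suppose that $A$ is slow, continuous in $r$, and
\begin{equation}\label{parax}
2ikrA'-r^{-1}LA-U_{2k}\bar A=\cO(R^{-\sigma}).
\end{equation}
Given real Cauchy data at $r=R$ with $[v](R)=A(R)+\cO(R^{-\sigma})$, there is a real $v$ on $[R,QR]\times\Sp$ with these data such that
\[
(P_k+U)v=\cO(R^{-\infty}),\qquad[v]=A+\cO(R^{-\sigma/2}).
\]
\end{proposition}

\begin{proof}
Put
\[
v_0=\re(Ae^{ikr})-\frac1r\re\sum_{\nu\in\cN,\ \nu\neq-2k}\frac{U_\nu Ae^{i(\nu+k)r}}{\nu(\nu+2k)} .
\]
In $(P_k+U)v_0$, the second term cancels the contributions of the frequencies $\nu\neq-2k$ up to $\cO(R^{-2})$. The remaining terms of order $R^{-1}$ are $-r^{-1}\re(e^{ikr}X)$, where $X$ is the left side of \eqref{parax}. Thus $(P_k+U)v_0=\cO(R^{-1-\sigma})$ on each piece, and $[v_0]=A+\cO(R^{-1})$.

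At the boundedly many break points $r_*$, the functions $v_0$ and $v_0'$ jump by $\cO(R^{-1})$. At $r_*=R$ they miss the given data by $\cO(R^{-\sigma})$. Remove each discrepancy by adding, for $r\geq r_*$, a function $(g_0(\omega)+(r-r_*)g_1(\omega))\chi(r-r_*)$, where $\chi$ is smooth, equals $1$ near $0$ and vanishes on $[1,\infty)$. The resulting function has a residual $f$ with $\int|f|_p\,dr\leq C_pR^{-\sigma}$. Subtract the function $w$ of Lemma \ref{duhamel}.
\end{proof}

We next record a consequence of the Talbot effect. Let $\cT(\tau)=e^{-i\tau\partial_y^2}$ act on $2\pi$-periodic functions of $y$. It is $2\pi$-periodic in $\tau$. For odd $q\geq3$, let $b$ be the $2\pi$-periodic function given on $[-\pi,\pi]$ by
\[
b(y)=\exp\Big(-\frac{1}{(2\pi/q)^2-y^2}\Big)\quad\text{if }|y|<2\pi/q,\qquad b(y)=0\quad\text{otherwise}.
\]
Then $0\leq b\leq1$, and $|\partial_y^2b|\leq C_\alpha b^{1-\alpha}$ for every $\alpha\in(0,1)$.

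\begin{lemma}\label{talbot}
There are $t_*\in(0,1)$ and $\tau_*,c_*>0$ such that $|\cT(\tau)(1-t+tb)|\geq c_*$ everywhere, in each of the following cases:
\begin{itemize}
\item[(i)] $0\leq t\leq t_*$ and $\dist(\tau,2\pi\Z)\leq2\tau_*$;
\item[(ii)] $t_*\leq t\leq1$ and $\dist(\tau,2\pi/q+2\pi\Z)\leq2\tau_*$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $\cT(2\pi/q)$ has the multiplier $e^{2\pi im^2/q}$, which is $q$-periodic in $m$. Therefore
\[
\cT(2\pi/q)b=\sum_{l=0}^{q-1}G_l\,b(y-2\pi l/q),\qquad G_l=\frac1q\sum_{m=0}^{q-1}e^{2\pi i(m^2+lm)/q}.
\]
Since $q$ is odd, $|G_0|=q^{-1/2}$, and completing the square shows that each $G_l/G_0$ is a $q$-th root of unity. At any point, exactly one or two of the translates of $b$ are positive. Two such terms cannot cancel, because $-1$ is not a $q$-th root of unity. So $\cT(2\pi/q)b$ has no zeros, and (ii) follows by continuity if $t_*$ is close to $1$ and $\tau_*$ is small. Case (i) follows by continuity from $1-t+tb\geq1-t_*$.
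\end{proof}

The next proposition is the core of the construction. It reduces $n$ amplitudes by a common factor $\theta$ on an annulus whose radii have ratio much smaller than $\theta^{-2}$, and the bound on the potential does not grow with $n$.

\begin{proposition}\label{block}
For every $n\geq1$ there are $a_n<a$, $Q_0>1$ and $\theta\in(0,1)$ with $16Q_0\theta^2\leq1$, and a finite symmetric set
\begin{equation}\label{Nn}
\cN_n\subset\{\pm2k_1,\dots,\pm2k_n\}\cup\{\nu:|\nu|>2k_*\},
\end{equation}
with the following property. For all large $R$ and all $\phi_1,\dots,\phi_n$, there are on $[R,Q_0R]\times\Sp$ a potential $U$ of the form \eqref{osc}, with $\cN=\cN_n$ and $|U|\leq a_n/r$, and slow continuous functions $A_1,\dots,A_n$. They satisfy \eqref{parax} with $k=k_j$, $A=A_j$ and $\sigma=\frac12$, and
\[
A_j(R)=e^{i\phi_j},\qquad A_j(Q_0R)=\theta e^{i\phi_j}.
\]
\end{proposition}

\begin{proof}
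\emph{Step 1: parameters.} Fix $\gamma$ with $1<\gamma<\min\{\pi/2,k_*/k_1,\dots,k_*/k_n\}$. Choose real trigonometric polynomials
\[
F_j(t)=2k_j\gamma\sin t+\sum_{l\geq2}f_{jl}\sin lt,\qquad\|F_j\|_\infty<a,
\]
as follows. If $k_j\leq k_*/2$, take all $f_{jl}=0$; then $2k_j\gamma\leq2a\gamma/\pi<a$. Otherwise take a multiple of a Fej\'er mean of $\operatorname{sgn}\sin t$ of high order. This works because these means are bounded by $1$, their first coefficient tends to $4/\pi$, and $2k_j\gamma<4a/\pi$. Let $\cN_n$ consist of the numbers $\pm2k_j$ and of those $\pm2lk_j$ with $f_{jl}\neq0$. Then \eqref{Nn} holds.

Fix $\alpha>0$ with $\alpha+1/\gamma<1$, and then an integer $K\geq2$ with
\begin{equation}\label{K}
2(K-1)>2K(\alpha+1/\gamma)+6n .
\end{equation}
Choose $K$ pairs of antipodal open caps on $\Sp$, all mutually disjoint. A small number $\delta>0$ will be chosen last. Put
\[
s_1=2\alpha\ln(1/\delta),\qquad s_+=s_1+\frac2\gamma\ln(1+1/\delta).
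\]
Take $q=2n+1$ and $b_j(y)=b(y-4\pi j/q)$ for $1\leq j\leq n$. The sets $\{b_j>0\}$ are disjoint.

In Steps 2 to 4 we work with one pair of caps, centered at $\pm e$. Choose smooth $\chi_1,\chi_2:\Sp\to[0,1]$ with $\chi_1=0$ near $\pm e$, $\chi_1=1$ near $\supp\chi_2$, and $\chi_2=1$ outside the two caps. We construct functions $\mathcal A_j$ and $Z_j$ of $(s,\omega,y)$, periodic in $y$, that solve
\begin{equation}\label{model}
2ik_j\partial_s\mathcal A_j+e^{-s}\partial_y^2\mathcal A_j=Z_j\overline{\mathcal A_j}.
\end{equation}
Here $\omega$ is only a parameter.

\emph{Step 2: sorting.} For each real $\tau_0$, the set
\[
J_j(\tau_0)=\big\{s<0:\dist\big(e^{-s}/(2k_j),\tau_0+2\pi\Z\big)\leq\tau_*\big\}
\]
is a locally finite union of intervals of infinite total length. Hence there are $s_-<0$ and nondecreasing piecewise linear functions $g_j,\tilde g_j$ with the following properties. Both go from $0$ at $s_-$ to $1$ at $0$, and are constant afterwards. The function $g_j$ increases only on $J_j(0)$. The function $\tilde g_j$ increases only on $J_j(2\pi/q)$, and only after $g_j$ has reached $1$. Their slopes are as small as we wish. None of this depends on $\delta$.

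For $s_-\leq s\leq s_1$, set
\begin{gather*}
t_j=t_*\chi_1g_j+(1-\delta-t_*)\chi_2\tilde g_j,\qquad\tau_j=\frac{e^{-s}-e^{-s_1}}{2k_j},\\
\mathcal A_j=\cT(\tau_j)(1-t_j+t_jb_j).
\end{gather*}
Then \eqref{model} holds with
\[
Z_j=2ik_j(\partial_st_j)\,\frac{\cT(\tau_j)(b_j-1)}{\overline{\mathcal A_j}},
\]
understood as $0$ where $\partial_st_j=0$. For small $\delta$ we have $e^{-s_1}/(2k_j)\leq\tau_*$. Lemma \ref{talbot} then gives $|\mathcal A_j|\geq c_*$ while $g_j$ increases, and also for $\omega$ near $\supp\chi_2$ while $\tilde g_j$ increases. So $Z_j$ is smooth in $(\omega,y)$ and piecewise smooth in $s$. We choose the slopes so small, independently of $\delta$, that $2\sum_j|Z_j|\leq a/2$.

At $s=s_-$ we have $\mathcal A_j=1$. At $s=s_1$ we have $\mathcal A_j=m+(1-m)b_j$, where
\[
m(\omega)=1-t_*\chi_1-(1-\delta-t_*)\chi_2\in[\delta,1].
\]
Outside the two caps, $m=\delta$.

\emph{Step 3: damping.} For $s_1\leq s\leq s_+$, set
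\[
\xi(s)=(1+\delta)e^{-\gamma(s-s_1)/2}-\delta,\qquad\mathcal A_j=m+\xi(1-m)b_j .
\]
The function $\xi$ decreases from $1$ to $0$, so $\mathcal A_j=m$ at $s=s_+$. Define
\[
\varrho_j=-\frac2\gamma\frac{\partial_s\mathcal A_j}{\mathcal A_j}=\frac{(\xi+\delta)(1-m)b_j}{m+\xi(1-m)b_j}.
\]
Since $m\geq\delta$, we have $0\leq\varrho_j\leq1$. Also $\varrho_j=0$ wherever $b_j=0$. Equation \eqref{model} holds with
\[
Z_j=-ik_j\gamma\varrho_j+e^{-s}\frac{\partial_y^2\mathcal A_j}{\mathcal A_j},
\]
and the last term is small:
\begin{equation}\label{diffr}
e^{-s}\frac{|\partial_y^2\mathcal A_j|}{\mathcal A_j}\leq e^{-s_1}\frac{|\partial_y^2b_j|}{\delta+b_j}\leq C\delta^{2\alpha}\delta^{-\alpha}=C\delta^\alpha .
\end{equation}
For $s<s_1$ we put $\varrho_j=0$.

\emph{Step 4: the potential.} Let $\rho$ be a radius comparable to $R$, and let $M=(\rho e^{-s_-})^{1/2}$. For $\rho\leq r\leq\rho e^{s_+-s_-}$, substitute
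\[
s=\ln(r/M^2),\qquad y=M\dist(\omega,e),
\]
and define
\begin{equation}\label{U}
rU=\sum_{j=1}^n\Big(2\re\big(Z_je^{2i\psi_j}\big)+\varrho_j\sum_{l\geq2}f_{jl}\sin2l\psi_j\Big).
\end{equation}
Near $\pm e$ we have $\mathcal A_j=1$ and $Z_j=\varrho_j=0$, so the singularities of the distance function do no harm, and all these functions are slow. By \eqref{Nn}, $U_{2k_j}=Z_je^{2i\phi_j}$.

For $s<s_1$ we have $r|U|\leq a/2$. For $s\geq s_1$,
\[
rU=\sum_j\varrho_jF_j(2\psi_j)+2e^{-s}\sum_j\frac{\partial_y^2\mathcal A_j}{\mathcal A_j}\cos2\psi_j .
\]
At each point at most one $\varrho_j$ is nonzero. By \eqref{diffr}, $r|U|\leq\max_j\|F_j\|_\infty+Cn\delta^\alpha$, which is less than $a$ for small $\delta$.

Let $E(\omega)$ be any smooth positive function independent of $R$. Since $|\nabla\dist(\omega,e)|=1$,
\[
-r^{-1}L(E\mathcal A_j)=e^{-s}E\,\partial_y^2\mathcal A_j+\cO(R^{-1/2}).
\]
By \eqref{model}, the function $A_j=e^{i\phi_j}E\mathcal A_j$ satisfies \eqref{parax} with $\sigma=\frac12$. It begins at $e^{i\phi_j}E$ and ends at $e^{i\phi_j}Em$.

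\emph{Step 5: return to a constant.} Starting with $\rho=R$ and $E=1$, carry out Step 4 for the $K$ pairs of caps in succession. The final envelope $E$ is the product of $K$ functions $m$. Each $\omega$ lies in at most one cap, so $\delta^K\leq E\leq\delta^{K-1}$.

Put $\theta=\delta^{K-1}$ and $s_0=6n\ln(1/\delta)$. Append one more annulus, on which $s=\ln r+\text{const}$ runs over $[0,s_0]$, and take
\[
A_j=e^{i\phi_j}E^{1-s/s_0}\theta^{s/s_0},\qquad Z_j=\frac{2ik_j}{s_0}\ln\frac\theta E,\qquad\varrho_j=0,
\]
with $U$ given by \eqref{U}. Here \eqref{parax} holds with error $\cO(R^{-1})$, and $r|U|\leq4nk_*\ln(1/\delta)/s_0<a/2$.

The ratio $Q_0$ of the last radius to the first satisfies, as $\delta\to0$,
\[
\ln Q_0=K(s_+-s_-)+s_0=\big(2K(\alpha+1/\gamma)+6n\big)\ln(1/\delta)+O(1).
\]
By \eqref{K}, $Q_0\theta^2\to0$. It remains to fix $\delta$ small enough.
\end{proof}

\section{resonant moment problems}

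In this section $n$ is fixed and $j$ runs from $1$ to $n$. We show that one real potential can cancel $n$ different errors. Put $K_0=2(1+k_*)$.

\begin{lemma}\label{control}
Let $\rho$ be large, $J=(\rho,\rho+1)$ and $0\leq\mu\leq K_0\rho$. For real $F_1,\dots,F_n\in L^2(J)$ there are real $W\in L^\infty(J)$ and $w_j\in H_0^2(J)$, depending linearly on the $F_j$, such that
\[
-w_j''+(\mu^2r^{-2}-k_j^2)w_j+W\cos\psi_j=-F_j
\]
and
\[
\|W\|_{L^\infty}+\sum_j\|w_j\|_{H^2}\leq C\sum_j\|F_j\|_{L^2}.
\]
The constant does not depend on $\rho$, $\mu$ or the phases.
\end{lemma}

\begin{proof}
Let $g_j^\pm$ solve $-g''+(\mu^2r^{-2}-k_j^2)g=0$ with Cauchy data $(1,0)$ and $(0,1)$ at $\rho$. The solution $w_j$ with zero data at $\rho$ has zero data at $\rho+1$ exactly when
\[
\int_J(F_j+W\cos\psi_j)g_j^\pm\,dr=0 .
\]
Look for $W$ in the span of the $2n$ functions $g_j^\pm\cos\psi_j$. It suffices to show that their Gram matrix has a uniformly bounded inverse.

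On $J$ we have $\mu^2r^{-2}=\mu_0^2+O(1/\rho)$ with $\mu_0=\mu/\rho\in[0,K_0]$. By compactness in $\mu_0$ and in the phases, it is enough to prove the following. If real solutions $g_j$ of $g_j''+(k_j^2-\mu_0^2)g_j=0$ satisfy $\sum_jg_j(t)\cos(k_jt+\varphi_j)=0$ on $(0,1)$, where the $\varphi_j$ are real, then all $g_j$ vanish.

Expand each summand in terms $p(t)e^{i\nu t}$, with polynomials $p$ and complex $\nu$. If $g_j\neq0$, then, since $g_j$ is real, the largest value of $\re\nu$ that occurs in the $j$-th summand is
\[
k_j+\sqrt{\max\{k_j^2-\mu_0^2,0\}} .
\]
This is strictly increasing in $k_j$. So the summand with the largest $k_j$ among those with $g_j\neq0$ cannot be cancelled by the others.
\end{proof}

\begin{lemma}\label{clean}
Let $0<\sigma\leq\frac12$. Suppose that $v_j$ are real functions on $[R,2R]\times\Sp$ with $P_jv_j=\cO(R^{-\infty})$, and that $v_j-\cos\psi_j$ and its $r$-derivative are $\cO(R^{-\sigma})$. Then there are a real $W=\cO(R^{-1-\sigma/2})$ and real functions $\tilde v_j=\cos\psi_j+\cO(R^{-\sigma/2})$ such that
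\[
(P_j+W)\tilde v_j=\cO(R^{-\infty}),
\]
$\tilde v_j=v_j$ near $r=R$, and $\tilde v_j=\cos\psi_j$ near $r=2R$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with $\chi=1$ on $[1,\frac43]$ and $\chi=0$ on $[\frac53,2]$. Put $h_j=\chi(r/R)(v_j-\cos\psi_j)$. Up to $\cO(R^{-\infty})$, the residual $P_j(\cos\psi_j+h_j)$ equals
\[
F_j^1=[P_j,\chi(r/R)](v_j-\cos\psi_j)=\cO(R^{-1-\sigma}).
\]
It is supported in a union $J$ of adjacent unit intervals compactly contained in $(R,2R)$.

Suppose that the current residuals are $F_j^i=\cO(R^{-1-i\sigma})$, supported in $J$. Apply Lemma \ref{control} with $\mu=0$ on each unit interval and for each fixed $\omega$. The solution operator is linear and independent of $\omega$, so it gives $W^i,w_j^i=\cO(R^{-1-i\sigma})$ supported in $J$. After adding $W^i$ to the potential and $w_j^i$ to the $j$-th function, the residuals are
\[
F_j^{i+1}=r^{-2}Lw_j^i+W^i\Big(h_j+\sum_{l\leq i}w_j^l\Big)+\Big(\sum_{l<i}W^l\Big)w_j^i=\cO(R^{-1-(i+1)\sigma}).
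\]
Stop after $N(R)$ steps. Here $N(R)\to\infty$ so slowly that the estimates above, for $i\leq N(R)+1$ and in the norms $|\cdot|_p$ with $p\leq N(R)$, hold with constants at most $R^{\sigma/4}$. Then $W=\sum_iW^i$ and $\tilde v_j=\cos\psi_j+h_j+\sum_iw_j^i$ have the stated properties.
\end{proof}

\section{construction of the potentials}

An \emph{$n$-state of radius $R$} consists of a real potential $V$ satisfying \eqref{coulomb} and real functions $u_1,\dots,u_n\in H^2_{loc}(\R^d)$ with two properties:
\begin{itemize}
\item[(a)] for $r>R$, we have $V=V_*$ and $u_j=c_jr^{-(d-1)/2}\cos\psi_j$, with amplitudes $0<c_j\leq1$;
\item[(b)] $f_j=(-\Delta+V-k_j^2)u_j$ vanishes on $B_1$.
\end{itemize}
By \eqref{polar}, $f_j$ also vanishes for $r>R$. The \emph{defect} of the state is
\[
\varepsilon=\max_{j\leq n}\|f_j\|_{L^2}/c_j .
\]
A state of radius $R$ is also a state of any larger radius. An \emph{extension} is a state $(\tilde V,\tilde u_j)$ of radius $\tilde R\geq R$, with at least as many functions, such that $\tilde V=V$ on $B_R$. The functions may change on $B_R$. We measure the change by
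\[
D_j=\|1_{B_{\tilde R}}\tilde u_j-1_{B_R}u_j\|_{L^2}.
\]

\begin{lemma}[Reducing the defect]\label{correct}
For each $n\geq1$ there is $\beta$ such that, for large $R$, every $n$-state of radius $R$ and defect $\varepsilon\leq R^{-\beta}$ has an extension of radius $2R$ with the same amplitudes and defect at most $\varepsilon/R$. Moreover,
\[
\|\tilde u_j-u_j\|_{L^2}\leq c_j/R,\qquad|\tilde V-V|_p\leq C_pR^{p+\beta-2}\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $\beta_0$ be admissible in Lemma \ref{solve} for $k_1,\dots,k_n$, and put $\beta=2\beta_0+d+2$. Solve $(-\Delta+V-k_j^2)w_j=-f_j$ by that lemma, and let $h_j=c_j^{-1}r^{(d-1)/2}w_j$. On $[R,2R]\times\Sp$ we have $P_jh_j=0$, and the $L^2$ norms of $h_j$ and $h_j'$ are at most $CR^{\beta_0}\varepsilon$.

Put $\rho=3R/2$ and $J=(\rho,\rho+1)$. Let $\chi(r)$ be a cutoff of fixed shape, equal to $1$ for $r\leq\rho$ and to $0$ for $r\geq\rho+1$. Set $F_j=[P_j,\chi]h_j$, which is supported in $\bar J$, and let $\Pi=\Pi_{K_0\rho}$.

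The high modes of $F_j$ are exponentially small. Indeed, let $h(r)$ be the coefficient of $h_j$ along a real harmonic in the range of $1-\Pi$. Then $h''=qh$ with $q\geq1$ on $[R,2R]$. The weight $\varpi=e^{\dist(r,\{R,2R\})/2}-1$ vanishes at both ends and satisfies $(\varpi')^2\leq\frac12\varpi^2+\frac12$. Hence
\[
\int|(\varpi h)'|^2+q\varpi^2h^2\,dr=\int(\varpi')^2h^2\,dr\leq\frac12\int(\varpi^2+1)h^2\,dr .
\]
It follows that $\|h\|_{H^1(J)}\leq Ce^{-R/4}\|h\|_{L^2(R,2R)}$. Summing over the harmonics gives
\[
\|(1-\Pi)F_j\|_{L^2}\leq Ce^{-R/4}R^{\beta_0}\varepsilon .
\]

For the low modes, apply Lemma \ref{control} to each real harmonic in the range of $\Pi$, with $\mu^2=\ell(\ell+d-2)$. We obtain real $W$ and $\tilde h_j$, supported in $\bar J\times\Sp$, with
\[
P_j\tilde h_j+W\cos\psi_j=-\Pi F_j,\qquad\|\tilde h_j\|_{L^2}+\sup_r\|W\|_{L^2(\Sp)}\leq CR^{\beta_0}\varepsilon .
\]
Since $W$ has degree $O(R)$, \eqref{nik} gives $|W|_p\leq C_pR^{p+\beta_0+d}\varepsilon$. In particular $|W|\leq CR^{-2}$, so $\tilde V=V+W$ satisfies \eqref{coulomb}.

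Set $\tilde u_j=u_j+\chi w_j+c_jr^{-(d-1)/2}\tilde h_j$. Its residual is
\[
c_jr^{-(d-1)/2}\big((1-\Pi)F_j+W(\chi h_j+\tilde h_j)\big).
\]
So the new defect is at most $Ce^{-R/4}R^{\beta_0}\varepsilon+CR^{2\beta_0+d}\varepsilon^2\leq\varepsilon/R$. Finally, $\|\tilde u_j-u_j\|_{L^2}\leq Cc_jR^{\beta_0}\varepsilon\leq c_j/R$.
\end{proof}

\begin{lemma}[One cycle]\label{cycle}
Let $n\geq1$, take $Q_0$ and $\theta$ from Proposition \ref{block}, and put $Q=4Q_0$. There is a function $\varepsilon_0(R)=O(R^{-\infty})$ such that, for large $R$, every $n$-state of radius $R$ and defect $\varepsilon\leq R^{-\beta-1}$ has an extension of radius $QR$ with amplitudes $\theta c_j$ and defect
\begin{equation}\label{recur}
\tilde\varepsilon\leq\frac{\varepsilon/\theta+\varepsilon_0(R)}{R}\leq(QR)^{-\beta-1}.
\end{equation}
It satisfies $\|\tilde u_j-u_j\|_{L^2(B_R)}\leq c_j/R$ and $D_j\leq Cc_j\sqrt R$. On $[R,QR]$, the function $\tilde V-V_*$ is the potential of Proposition \ref{block}, extended by zero, plus a term $U_*$ with
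\begin{equation}\label{rem}
|U_*|_p\leq C_pR^{-9/8}+C_pR^{p+\beta}(\varepsilon+\varepsilon_0(R)).
\end{equation}
\end{lemma}

\begin{proof}
Take $U$ and $A_j$ from Proposition \ref{block}. Extend them to $[Q_0R,2Q_0R]$ by $U=0$ and $A_j=\theta e^{i\phi_j}$. Apply Proposition \ref{average} with the Cauchy data of $\cos\psi_j$ at $r=R$. This gives functions $v_j$ with $[v_j]=A_j+\cO(R^{-1/4})$.

Next apply Lemma \ref{clean} to $v_j/\theta$ on $[Q_0R,2Q_0R]$. This adds a potential $\cO(R^{-9/8})$ and makes $v_j$ equal to $\theta\cos\psi_j$ near $2Q_0R$. Continue $u_j$ by $c_jr^{-(d-1)/2}v_j$. Since $a_n<a$, the bound \eqref{coulomb} holds for large $R$. We obtain a state of radius $2Q_0R$ and defect at most $\varepsilon/\theta+O(R^{-\infty})$, and the $v_j$ are uniformly bounded. Lemma \ref{correct} completes the cycle.
\end{proof}

By \eqref{recur}, the cycle can be repeated indefinitely. We need three facts about the repetition.

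First, for each $N$ and large $R$, \eqref{recur} gives $(QR)^N\tilde\varepsilon\leq\frac12R^N\varepsilon+C_N$. So the defects are $O(R^{-\infty})$ in terms of the current radius. The bounds are uniform over any family of initial states whose defects are $O(R^{-\infty})$.

Second, $\theta\sqrt Q\leq\frac12$, so $c_j\sqrt R$ is at least halved in each cycle. Starting from a fixed state, there is therefore $\sigma_0>0$ such that the state of radius $\rho$ has
\begin{equation}\label{credit}
c_j^2\leq C\rho^{-1-\sigma_0}.
\end{equation}

Third, and for the same reason, any number of cycles starting from radius $R$ and amplitudes $c_j$ give a total change
\begin{equation}\label{total}
D_j\leq Cc_j\sqrt R .
\end{equation}
For $n=0$, a cycle simply doubles the radius, $\cN_0$ is empty, and the defect is zero.

To introduce a new eigenvalue we use the following lemma, proved in the appendix. Let $\cH$ be the real Hilbert space of functions $A\in L^2(\Sp;\mathbb C)$ with $A(-\omega)=\overline{A(\omega)}$.

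\begin{lemma}\label{random}
For large $\lambda$ there is a random real odd function $\Theta$ on $\Sp$, with $\|\nabla^p\Theta\|_\infty\leq C_p\lambda^p$ for all $p\geq0$, such that every bounded linear functional $\mathcal F:\cH\to\R$ satisfies
\[
\mathbb P\Big(|\mathcal F(e^{i\Theta})|>t\lambda^{-(d-1)/2}\|\mathcal F\|\Big)\leq2e^{-t^2/C},\qquad t>0.
\]
\end{lemma}

\begin{lemma}[Adding an eigenvalue]\label{add}
Let $n\geq0$, and consider the $n$-states obtained by repeating the cycle from a fixed one. For large $\rho$, the state of radius $\rho$ in this sequence extends to an $(n+1)$-state of some radius $\tilde R$, with defect $O(\tilde R^{-\infty})$ and $\|\tilde u_{n+1}\|_{L^2(B_{\tilde R})}\geq1$. For $j\leq n$,
\begin{equation}\label{small}
D_j+\tilde c_j\tilde R^{1/2}\to0\qquad\text{as }\rho\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
Put $k=k_{n+1}$ and $\phi=\phi_{n+1}=-\pi(d-1)/4$.

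\emph{Step 1: the old functions.} For $0<\alpha\leq1/(16d^2)$, define $\lambda$ by $\lambda^{1-\alpha}=10k\rho$, and set
\[
\Lambda=\lambda^{1+2d\alpha},\qquad r_0=\Lambda\lambda^{d^2\alpha},\qquad\eta_0=\eta(r_0)=\lambda^{-2d^2\alpha}.
\]
Then $r_0^{-1/8}\leq\eta_0$ and $\lambda^{\alpha-1}\leq\eta_0$. By \eqref{credit}, we can fix $\alpha$ so small that $c_j^2r_0\to0$ as $\rho\to\infty$.

Regard the given state as having radius $r_0$, so that $V=V_*$ on $[\rho,r_0]$. Repeat the cycle from there, and stop at the first radius $R\geq\lambda^{2+2d\alpha}$. The norms $|\cdot|_p$ and $\|\cdot\|_p$ now refer to this $R$. The defect is $O(R^{-\infty})$. By \eqref{total}, the changes $D_j$, and the new amplitudes multiplied by $\sqrt R$, are $O(c_j\sqrt{r_0})$.

Let $U=V-V_*$ on $[r_0,R]$. By \eqref{Nn}, $2k\notin\cN_n$. Together with \eqref{rem} and the bounds on the defects, this shows that $U$ satisfies the hypotheses of Lemma \ref{passive}.

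\emph{Step 2: a linear family of new functions.} Let $\Pi$ be the projection onto the harmonics of degrees $\lambda^{1-\alpha}\leq\ell\leq\lambda^{1+\alpha}$. For $A\in\cH$, let $A_\ell$ be its component of degree $\ell$. By parity, $i^\ell A_\ell$ is real. With $\nu_\ell=(\ell(\ell+d-2)+\frac14)^{1/2}$, the function
\[
v^0=\sqrt{\pi kr/2}\sum_{\lambda^{1-\alpha}\leq\ell\leq\lambda^{1+\alpha}}J_{\nu_\ell}(kr)\,i^\ell A_\ell
\]
is real and solves $P_kv^0=0$. The Bessel function satisfies $|J_\nu(t)|\leq(et/2\nu)^\nu$ for $t>0$. Hence $v^0$ and its $r$-derivative are $O(\lambda^{-\infty})\|A\|_0$ for $\rho\leq r\leq2\rho$.

Define $v$ on $[0,r_0]$ as $v^0$ multiplied by a cutoff that vanishes for $r\leq\rho$ and equals $1$ for $r\geq2\rho$. Continue it to $[r_0,R]$ as the solution of \eqref{trunc} with $f=0$. Then $v$ depends real-linearly on $A$.

For $r\geq r_0$, the function $v^0$ solves \eqref{trunc} with $U=f=0$. We have $\sqrt{\pi t/2}\,J_\nu(t)=\cos(t-\pi\nu/2-\pi/4)+o(1)$ as $t\to\infty$, with the corresponding formula for the derivative. Also $\nu_\ell=\ell+(d-2)/2+O(1/\ell)$. So the variable $\zeta$ of $v^0$ tends to $e^{i\phi}\sum(1+O(1/\ell))A_\ell$ as $r\to\infty$.

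Apply Lemma \ref{passive} first to $v^0$ between $r_0$ and $\infty$, and then to $v$ on $[r_0,R]$. Since $\lambda^{1+\alpha}\leq\sqrt R$, we have $\|\Pi A\|_p\leq C_p\|A\|_0$, and we obtain
\begin{equation}\label{X}
e^{-i\phi}[v](R)=e^{i\Phi(R)}\Pi A+XA,\qquad\|XA\|_p\leq C_p\eta_0\|A\|_0 ,
\end{equation}
where $X$ is real-linear. We also obtain $\|v\|_p\leq C_p\|A\|_0$ on $[r_0,R]$. Since $\sqrt R/\Lambda\leq C\lambda^{-d\alpha}$, \eqref{truncerr} shows that the residual of $r^{-(d-1)/2}v$ in $L^2(B_R)$ is $O(\lambda^{-\infty})\|A\|_0$.

\emph{Step 3: choosing the amplitude.} Take $A=e^{i\Theta}$ from Lemma \ref{random}. The potential, and hence $X$, does not depend on $\Theta$. The part of $A$ of degree above $\lambda^{1+\alpha}$ is $\cO(R^{-\infty})$. Up to this part, \eqref{X} gives $e^{-i\phi}[v](R)-A=YA$, where
\[
YA=-\sum_{\ell<\lambda^{1-\alpha}}A_\ell+(e^{i\Phi(R)}-1)\Pi A+XA .
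\]
We have $\|\Phi(R)\Pi\|\leq C\lambda^{2+2\alpha}/R\leq C\lambda^{-2(d-1)\alpha}$. Use \eqref{nik} for the first two terms and \eqref{sob} for the third. For every $\omega$, the functional $A\mapsto(YA)(\omega)$ then has norm at most
\[
C\lambda^{(d-1)/2}\Big(\lambda^{-(d-1)\alpha/2}+\lambda^{-3(d-1)\alpha/2}+\lambda^{d(d-1)\alpha/2}\eta_0\Big)\leq C\lambda^{(d-1)/2-\alpha/2}.
\]
By \eqref{sob} and \eqref{X}, $|Ye^{i\Theta}|_p\leq C_pR^{(d-1)/4}$ for every $p$ and every $\Theta$. In particular, the supremum of $|Ye^{i\Theta}|$ is attained up to $\lambda^{-1}$ on a fixed net whose cardinality is a power of $\lambda$. Apply Lemma \ref{random} with $t=\lambda^{\alpha/8}$ to the real and imaginary parts at the points of this net. For large $\lambda$, some $\Theta$ satisfies $|Ye^{i\Theta}|_0\leq\lambda^{-\alpha/4}$. Fix it.

The interpolation inequality in \eqref{sob}, with $q$ large, gives $|Ye^{i\Theta}|_p\leq C_p\lambda^{-\alpha/5}$ for every $p$. Since $R\leq\lambda^3$,
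\begin{equation}\label{out}
[v](R)=e^{i\phi}e^{i\Theta}+\cO(R^{-\sigma}),\qquad\sigma=\alpha/15 .
\end{equation}

\emph{Step 4: making the new function radial.} For $s=\ln(r/R)\in[0,s_*]$, put
\[
\mathcal A=e^{i(1-s/s_*)\Theta},\qquad Z=2ik\,\frac{\partial_s\mathcal A}{\overline{\mathcal A}},\qquad U=\frac2r\re\big(Ze^{2i\psi_{n+1}}\big).
\]
Since $|Z|\leq2k\|\Theta\|_\infty/s_*$, we can fix $s_*$, independently of $\rho$, so that $|U|\leq a/(2r)$. Let $\tilde R=2e^{s_*}R$, and put $\mathcal A=1$ and $U=0$ on $[\tilde R/2,\tilde R]$.

We have $r^{-1}L\mathcal A=\cO(\lambda^2/R)=\cO(R^{-\sigma})$, so $e^{i\phi}\mathcal A$ satisfies \eqref{parax} for $k_{n+1}$. For $j\leq n$ we have $U_{2k_j}=0$, so the constant $e^{i\phi_j}$ satisfies \eqref{parax} for $k_j$. By \eqref{out}, Proposition \ref{average} continues all $n+1$ functions to $[R,\tilde R]$. Lemma \ref{clean}, applied on $[\tilde R/2,\tilde R]$, then gives an $(n+1)$-state of radius $\tilde R$ and defect $O(\tilde R^{-\infty})$.

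The new function has amplitude $1$, and on the last annulus it equals $r^{-(d-1)/2}(\cos\psi_{n+1}+o(1))$. So its norm on $B_{\tilde R}$ exceeds $1$. The old amplitudes are unchanged in this step, and $\tilde R/R$ is fixed. Thus the left side of \eqref{small} is $O(c_j\sqrt{r_0})$, which tends to zero.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Choose $r_*\geq1$ so large that $B_{r_*}$ contains the given ball and $V_*1_{\{r\geq r_*\}}$ satisfies \eqref{coulomb}. This potential is a $0$-state.

Suppose that we have an $n$-state from which the cycle can be repeated. Repeat it up to a radius $\rho_n\geq n$, and denote the resulting state by $(V^{(n)},u_j^{(n)})$. Then apply Lemma \ref{add}. By that lemma and \eqref{total}, we can take $\rho_n$ so large that the following hold:
\begin{itemize}
\item[(i)] the state $(V^{(n)},u_j^{(n)})$ has defect at most $2^{-n}$;
\item[(ii)] the cycle can be repeated from the new $(n+1)$-state, and the reciprocals of the radii in this repetition add up to at most $\frac12$;
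\item[(iii)] for $j\leq n$, the change $D_j$ from $(V^{(n)},u_j^{(n)})$ to any state in this repetition is at most $2^{-n-3}$.
\end{itemize}
This defines $(V^{(n)},u_j^{(n)})$ for all $n$.

Each state extends the previous one, so there is a potential $V$ with $V=V^{(n)}$ on $B_{\rho_n}$ for all $n$. It satisfies \eqref{coulomb} and vanishes on $B_{r_*}$. By (iii), for each $j$ the functions $1_{B_{\rho_n}}u_j^{(n)}$ converge in $L^2(\R^d)$ to some $u_j$.

When the $j$-th function is introduced, its norm on the ball of that state is at least $1$. By Lemma \ref{cycle} and (ii), the following cycles change it on that ball by at most $\frac12$. By (iii), $\|u_j\|_{L^2}\geq\frac12-\frac18>0$.

By (i), $(-\Delta+V-k_j^2)u_j^{(n)}\to0$ in $L^2$ on every ball. Hence $(-\Delta+V)u_j=k_j^2u_j$ in the sense of distributions. Since $V$ is bounded, $u_j\in H^2(\R^d)$. Thus every $k_j^2$ is an eigenvalue of $H$.
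\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{iff}}]
If $S$ is bounded, apply Theorem \ref{main} with any $a$ such that $S\subset(0,4a^2/\pi^2)$. Conversely, if $\limsup|x||V(x)|\leq a$, then by Kato's theorem \cite{Kato} no eigenvalue exceeds $a^2$.
\end{proof}

\section{Appendix}

\begin{proof}[\textbf{Proof of Lemma \ref{random}}]
Let $\{\omega_l\}$ be a maximal $\lambda^{-1}$-separated subset of $\Sp$. Choose smooth $\chi_l$, equal to $1$ within distance $1/\lambda$ of $\omega_l$ and supported within distance $2/\lambda$, with $\|\nabla^p\chi_l\|_\infty\leq C_p\lambda^p$. Let $\xi_l$ be independent random variables taking the values $\pm\pi/2$ with equal probability, and put
\[
\Theta(\omega)=\sum_l\xi_l\big(\chi_l(\omega)-\chi_l(-\omega)\big).
\]
This function is odd, so $e^{i\Theta}\in\cH$. The sets $\Omega_l=\supp\chi_l\cup(-\supp\chi_l)$ have bounded overlap, which gives the bounds on $\Theta$.

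For each $\omega$ there is an $l$ with $\chi_l(\omega)=1$ and $\chi_l(-\omega)=0$. Therefore
\[
\mathbb Ee^{i\Theta(\omega)}=\prod_l\cos\Big(\frac\pi2\big(\chi_l(\omega)-\chi_l(-\omega)\big)\Big)=0 .
\]
Write $\mathcal F(A)=\re\int_\Sp A\bar g\,d\omega$ with $\|g\|_{L^2}=\|\mathcal F\|$. Then $\mathbb E\mathcal F(e^{i\Theta})=0$. Changing one variable $\xi_l$ changes $\mathcal F(e^{i\Theta})$ by at most
\[
d_l=2\int_{\Omega_l}|g|\,d\omega\leq C\lambda^{-(d-1)/2}\|g\|_{L^2(\Omega_l)},
\]
and $\sum_ld_l^2\leq C\lambda^{-(d-1)}\|\mathcal F\|^2$. The bounded differences inequality \cite{Mc} states that such a function of independent variables deviates from its mean by more than $s$ with probability at most $2\exp(-2s^2/\sum_ld_l^2)$. This proves the lemma.
\end{proof}

\end{document}
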